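\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathop{}\!d}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A nonlocal $P$-function]{A nonlocal $P$-function and sharp inequalities\\ for fractional torsion and Riesz capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a $P$-function for the fractional torsion problem: a gradient quantity which is at most~$1$ for every domain, and equals~$1$ only for balls. The construction also works for negative orders, where the torsion problem becomes the equilibrium problem for Riesz potentials.

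We deduce that, for any compact set, the radius of the ball with the same torsional rigidity of order~$s$ is nonincreasing in~$s\in[-1,1]$. A special case is the 1945 conjecture of P\'olya and Szeg\H{o} that the disk has the largest Newtonian capacity among planar sets of given logarithmic capacity.

We also obtain a sharp pointwise comparison between torsion functions of different orders, rigidity results of Serrin type, and the Friedland--Hayman inequality for the fractional Laplacian. The latter gives the conjectured exponent in the fractional Alt--Caffarelli--Friedman formula.
\end{abstract}

\maketitle

\section{Introduction}

There are two classical proofs that only balls have a torsion function with constant normal derivative. Serrin's proof~\cite{Ser71} uses moving planes. It was carried over to the fractional Laplacian by Fall and Jarohs~\cite{FJ15}, and made quantitative in that setting by Dipierro, Poggesi, Thompson and Valdinoci~\cite{DPTV26}.

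Weinberger's proof~\cite{Wei71} uses a \emph{$P$-function}, that is, an expression in the solution and its gradient which obeys a maximum principle and is constant exactly for the ball. Such functions give sharp inequalities in every domain, and they underlie much of the quantitative theory in the local case, see e.g.~\cite{MP20}. The fractional Laplacian has no chain rule, and we know of no earlier $P$-function for its torsion problem.

In this paper we construct one. It is given by the same formula for all orders, so it allows us to compare \emph{different} orders on the same set, with sharp constants. This settles some open problems in potential theory.

\medskip

Let~$n\ge2$ and~$s\in[-1,1]$, with~$n+2s>0$, and let~$(-\Delta)^s$ be the operator with symbol~$|\xi|^{2s}$. For a compact set~$K\subset\R^n$, we define
\[
T_s(K):=\sup_\mu\frac{\mu(K)^2}{\E_s(\mu)},\qquad
\E_s(\mu):=\frac1{(2\pi)^n}\int_{\R^n}|\xi|^{2s}|\widehat\mu(\xi)|^2\dd\xi ,
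\]
where~$\mu$ ranges over the nonzero finite nonnegative measures on~$K$. The ball with the same value of~$T_s$ has radius
\[
R_s(K):=\left(\frac{T_s(K)}{T_s(\overline{B_1})}\right)^{\frac1{n+2s}} .
\]
For~$s>0$, $T_s$ is the (fractional) torsional rigidity, and~$T_0$ is the volume. For~$s<0$,
\begin{equation}\label{eq:cap}
R_s(K)=\frac{\Cp_{n+2s}(K)}{\Cp_{n+2s}(\overline{B_1})},\qquad\text{where}\quad
\Cp_p(K):=\left(\inf_{\mu(K)=1}\iint\frac{\dd\mu(x)\dd\mu(z)}{|x-z|^{p}}\right)^{-\frac1p}
\end{equation}
is the Riesz capacity. When~$n=2$ we also define~$R_{-1}(K):=\Cp_0(K)$, the logarithmic capacity.

Our main result reads as follows.

\begin{thm}\label{thm:main}
Let~$K\subset\R^n$ be compact. Then
\[
R_s(K)\le R_t(K)\qquad\text{whenever }-1\le t<s\le1 .
\]
If~$R_s(K)=R_t(K)=R>0$ for one such pair, then~$K$ contains a closed ball of radius~$R$. If in addition~$K$ is the closure of an open set, then~$K$ is that ball.
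\end{thm}

When one of the two orders is~$0$, the inequality is known by symmetrization. It is then the Saint-Venant or the isocapacitary inequality, see~\cite{PS51} for the local cases and~\cite{Wat83,BCV20,GNR26} for the fractional ones. Symmetrization does not compare two orders of the same sign, because it moves both quantities in the same direction. (For the analogous question about two fractional perimeters, see~\cite{ACMM26}.) For negative orders, Theorem~\ref{thm:main} and the value~$\Cp_1(\overline{B_1})=2/\pi$ in the plane give:

\begin{cor}\label{cor:PS}
If~$n-2\le p<p'<n$, then balls maximize~$\Cp_{p'}(K)/\Cp_p(K)$ among compact sets~$K\subset\R^n$ with~$\Cp_p(K)>0$. In particular,
\begin{equation}\label{eq:PS}
\Cp_1(K)\le\frac2\pi\,\Cp_0(K)\qquad\text{for every compact }K\subset\R^2 .
\end{equation}
\end{cor}

In~\eqref{eq:PS}, $\Cp_1(K)$ is the electrostatic capacity of the plate~$K$ in~$\R^3$. This inequality was conjectured by P\'olya and Szeg\H{o}~\cite{PS45}. The general statement belongs to a family of conjectures of Clark and Laugesen~\cite{CL24}, where~\eqref{eq:PS} is listed as open. We are not aware of an earlier proof. Our method does not reach the exponents~$p<n-2$.

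\medskip

For positive orders the comparison holds pointwise. Let~$\Om$ be a bounded open set, let~$s\in(0,1]$, and let~$u_s\in H^s(\R^n)$ be the weak solution of
\begin{equation}\label{eq:torsion}
\begin{cases}
(-\Delta)^su_s=1&\text{in }\Om,\\
u_s=0&\text{a.e. in }\R^n\setminus\Om ,
\end{cases}
\end{equation}
as defined in Section~\ref{sec:notation}. We set
\[
w_s:=\left(\frac{u_s}{\gamma_{n,s}}\right)^{\frac1s},\qquad
\gamma_{n,s}:=\frac{4^{-s}\,\Gamma(\frac n2)}{\Gamma(\frac n2+s)\Gamma(1+s)} .
\]
For~$x\in\Om$ we also set
\[
w_0(x):=r^2\exp\left(\frac2{|\Sph^{n-1}|}\int_{\Om\setminus B_r(x)}\frac{\dd z}{|x-z|^n}\right),
\]
which does not depend on the choice of~$B_r(x)\subset\Om$. For~$\Om=B_R$, all these functions equal~$R^2-|x|^2$ in~$\Om$.

\begin{thm}\label{thm:pointwise}
Let~$\Om\subset\R^n$ be a bounded open set and let~$0\le t<s\le1$. Then
\[
w_s\le w_t\qquad\text{in }\Om .
\]
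If equality holds at one point of~$\Om$, then~$\Om$ is a ball, up to a set of measure zero.
\end{thm}

In particular~$\gamma_{n,s}(2nu_1)^s\le u_s\le\gamma_{n,s}w_0^s$, and both bounds are sharp. The closest earlier result that we know is due to Jarohs, Salda\~na and Weth~\cite{JSW20}. Using the logarithmic Laplacian, they characterized the smooth domains for which~$u_s$ itself decreases in~$s$, and estimated~$\sup u_s$.

When~$\Om$ is of class~$C^2$, the quotient of~$u_s$ by the $s$-th power of the distance to~$\pa\Om$ is continuous in~$\overline\Om$, see~\cite{RS14}. Its boundary value is the modulus of the fractional normal derivative~$\pa_\nu^su_s$, which we normalize as
\[
q_s:=\frac12\left(\frac{|\pa^s_\nu u_s|}{\gamma_{n,s}}\right)^{\frac1s},
\]
so that~$q_s=R$ for~$\Om=B_R$.

\begin{cor}\label{cor:serrin}
Let~$\Om$ be a bounded open set of class~$C^2$ which is not a ball. If~$0<t<s\le1$, then~$q_s<q_t$ at every point of~$\pa\Om$. Moreover,
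\begin{equation}\label{eq:HK}
\int_{\pa\Om}q_s\dd\mathcal H^{n-1}>n|\Om|\qquad\text{for all }s\in(0,1).
\end{equation}
\end{cor}

Thus the overdetermined condition~$q_s=q_t$ forces~$\Om$ to be a ball even if it is imposed at a single point. For~$s<1$, so does the one-sided condition~$q_s\le n|\Om|/|\pa\Om|$. Here the constant is prescribed: we do not recover the theorem of~\cite{FJ15}, where it is arbitrary, nor the stability estimate of~\cite{DPTV26}.

\medskip

The next application concerns cones. For~$s\in(0,1)$ and an open set~$\Sigma\subset\Sph^{n-1}$, the \emph{characteristic exponent}~$\alpha=\alpha_s(\Sigma)\ge0$ is defined by
\begin{equation}\label{eq:alpha}
\alpha(\alpha+n-2s)=\min_f\frac{\int_{\Sph^n_+}y^{1-2s}|\nabla_{\Sph^n}f|^2}{\int_{\Sph^n_+}y^{1-2s}f^2}.
\end{equation}
Here~$\Sph^n_+:=\{(x,y)\in\Sph^n:y>0\}$, and the trace of~$f$ vanishes a.e.\ on~$\Sph^{n-1}\setminus\Sigma$.

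\begin{thm}\label{thm:FH}
We have that
\[
\alpha_s(\Sigma)\ge2s\left(1-\frac{|\Sigma|}{|\Sph^{n-1}|}\right).
\]
In particular, $\alpha_s(\Sigma_1)+\alpha_s(\Sigma_2)\ge2s$ whenever~$\Sigma_1$ and~$\Sigma_2$ are disjoint.
\end{thm}

The local counterpart is the inequality of Friedland and Hayman~\cite{FH76}. Terracini, Verzini and Zilio~\cite{TVZ14,TVZ16} proved a fractional Alt--Caffarelli--Friedman monotonicity formula whose exponent~$\nu_s^{\rm ACF}$ is the infimum of~$\frac12(\alpha_s(\Sigma_1)+\alpha_s(\Sigma_2))$ over disjoint pairs. Since a hemisphere has exponent~$s$, Theorem~\ref{thm:FH} shows that~$\nu_s^{\rm ACF}=s$. This is the conjectured value, see~\cite{TTV18}, where the limit of~$\nu_s^{\rm ACF}$ as~$s\to1$ is determined.

\medskip

All these results come from one gradient estimate. Write~$X=(x,y)\in\R^{n+1}_+:=\R^n\times(0,\infty)$ and identify~$z\in\R^n$ with~$(z,0)$. For~$s\in(-1,1)$ and a nonnegative measure~$\mu$ on~$\R^n$, let
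\[
\Phi_s[\mu](X):=\kappa_s\int_{\R^n}\frac{\dd\mu(z)}{|X-z|^{n+2s}},\quad
\kappa_s:=\frac{\Gamma(\frac n2+s)}{\pi^{n/2}\Gamma(1+s)},\quad
g_s(\zeta):=\int_\zeta^\infty\frac{\dd\tau}{\tau^{1+s}(1+\tau)^{n/2}} .
\]
We call~$\mu$ \emph{$s$-admissible} if it is nonzero, finite, compactly supported, and
\[
\gamma_{n,s}(-\Delta)^s\mu\le1\qquad\text{in }\R^n
\]
in the sense of distributions. For instance, $w_s^s\dd x$ is $s$-admissible.

\begin{thm}\label{thm:P}
Let~$s\in(-1,1)\setminus\{0\}$ and let~$\mu$ be $s$-admissible. Define~$\zeta:\R^{n+1}_+\to(0,\infty)$ by~$g_s(\zeta)=\Phi_s[\mu]$. Then
\begin{equation}\label{eq:P}
P:=y^2\left|\nabla\log\frac\zeta y\right|^2\le1\qquad\text{in }\R^{n+1}_+ .
\end{equation}
If~$P=1$ at one point, then~$\mu=(R^2-|x-x_0|^2)_+^s\dd x$ for some~$x_0\in\R^n$ and~$R>0$.
\end{thm}

Inequality~\eqref{eq:P} says that~$\log(\zeta/y)$ is $1$-Lipschitz in the hyperbolic metric. For a ball, this function is, up to a constant, the signed hyperbolic distance from a hemisphere.

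Composing a solution with the inverse of a model profile is a standard way to obtain gradient bounds like Modica's~\cite{Mod85}. Bochner's formula in a conformal metric was applied to capacitary potentials in~\cite{AM20}. We also use the extension of~\cite{CS07}, whose link with hyperbolic geometry is explained in~\cite{CG11}. For~$s=0$, and on~$\{y=0\}$ away from the support of~$\mu$, \eqref{eq:P} formally reduces to a sharp inequality of Tkachev~\cite{Tka05} for the exponential transform studied in~\cite{GP03}. The function~$w_0$ is an interior version of that transform.

\medskip

Section~\ref{sec:P} contains the proof of Theorem~\ref{thm:P}. In Section~\ref{sec:compare} we derive from it a sharp substitute for the chain rule (Proposition~\ref{prop:chain}) and prove the other results.

\section{A nonlocal $P$-function}\label{sec:P}

\subsection{Notation and setting}\label{sec:notation}
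We identify a function~$v$ with the measure~$v\dd x$, and we write~$\jx:=(1+|x|^2)^{1/2}$. The symbol~$a_+^s$ means~$0$ when~$a\le0$, also for~$s\le 0$. We set
\[
m_s(\zeta):=-\zeta g_s'(\zeta)=\zeta^{-s}(1+\zeta)^{-n/2},\qquad
L_s:=\Delta+\frac{1+2s}y\,\pa_y ,
\]
where~$\Delta$ acts on all the variables~$(x,y)$. The operator~$L_s$ annihilates~$\Phi_s[\mu]$ and~$y^{-2s}$.

For~$s>0$, the kernels~$\kk^s_y(x):=s\kappa_sy^{2s}(|x|^2+y^2)^{-(n+2s)/2}$ have integral one and form an approximate identity as~$y\to0$. We have that
\begin{equation}\label{eq:kernels}
sy^{2s}\Phi_s[\mu]=\kk^s_y*\mu\quad(s>0),\qquad
-y^{1+2s}\pa_y\Phi_s[\mu]=2\,\kk^{1+s}_y*\mu\quad(s>-1).
\end{equation}

Let~$s\in(0,1)$ and~$\ell_s:=\Gamma(1-s)\Gamma(\frac n2+s)/\Gamma(\frac n2)$. By~\cite{CS07},
\begin{equation}\label{eq:CS}
\lim_{y\to0}\frac{v-\kk^s_y*v}{y^{2s}}=-\frac1{2s}\lim_{y\to0}y^{1-2s}\pa_y(\kk^s_y*v)=\ell_s\gamma_{n,s}(-\Delta)^sv .
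\end{equation}
If~$|v|\le C\jx^\beta$ with~$\beta<2s$, the limits are locally uniform in any open set where~$v$ is smooth. They are uniform in~$\R^n$ if~$v\in C_c^\infty(\R^n)$. The constant~$c_{n,s}$ in the singular integral formula for~$(-\Delta)^s$ satisfies
\begin{equation}\label{eq:cns}
\frac1{c_{n,s}\gamma_{n,s}}=\frac{|\Sph^{n-1}|}{2s}\,\Gamma(1+s)\Gamma(1-s)=\frac{|\Sph^{n-1}|}{2s}+O(s)\qquad\text{as }s\to0 .
\end{equation}
An integration by parts and the substitution~$\tau=\zeta r^{-1/s}$ give, respectively,
\begin{align}
m_s(\zeta)-sg_s(\zeta)&=\frac n2\int_\zeta^\infty\frac{\dd\tau}{\tau^s(1+\tau)^{n/2+1}},\label{eq:g1}\\
s\zeta^sg_s(\zeta)&=\int_0^1(1+\zeta r^{-1/s})^{-n/2}\dd r .\label{eq:g2}
\end{align}
The quantity in~\eqref{eq:g1} is positive and tends to~$\ell_s$ as~$\zeta\to0$. The function~$\zeta^{-s}-sg_s(\zeta)$ has the same limit and is decreasing. The quantity in~\eqref{eq:g2} is at most~$1$, increases with~$s$, and tends to~$1$ as~$\zeta\to0$. Hence, for~$0<t<s<1$,
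\begin{equation}\label{eq:g3}
\zeta^{-t}-\ell_t\le tg_t(\zeta)\le\big(sg_s(\zeta)\big)^{t/s}.
\end{equation}

For~$s\in(-1,0)$, the number~$g_s(0)=\Gamma(-s)\Gamma(\frac n2+s)/\Gamma(\frac n2)$ is finite, and the formula for the Riesz kernel gives
\begin{equation}\label{eq:riesz}
\Phi_s[\mu](x,0)=g_s(0)\,\gamma_{n,s}(-\Delta)^s\mu(x).
\end{equation}
This function is lower semicontinuous, and~$\Phi_s[\mu]$ is strictly decreasing in~$y$. So~$0<\Phi_s[\mu]<g_s(0)$ in~$\R^{n+1}_+$ if~$\mu$ is $s$-admissible. Therefore, for both signs of~$s$, the function~$\zeta$ in Theorem~\ref{thm:P} is well defined and smooth, and~$\pa_y\zeta>0$.

Let~$\omega_s:=\int(1-|x|^2)^s_+\dd x=2/((n+2s)\kappa_s)$. If~$\mu$ has compact support and mass~$\omega_sR^{n+2s}$, then, as~$|X|\to\infty$ and~$\zeta\to\infty$,
\begin{equation}\label{eq:infty}
\Phi_s[\mu](X)\sim\frac2{n+2s}\left(\frac R{|X|}\right)^{n+2s},\qquad
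g_s(\zeta)\sim\frac{2\,m_s(\zeta)}{n+2s}\sim\frac{2\,\zeta^{-(n+2s)/2}}{n+2s}.
\end{equation}
In particular, the function~$\zeta$ associated with~$\mu$ satisfies~$\zeta(X)\sim|X|^2/R^2$.

For~$s\in(0,1]$ and a bounded Borel set~$E$, the \emph{torsion function} of~$E$ is the minimizer of~$J(v):=\frac12\E_s(v)-\int v$ among the functions~$v\in H^s(\R^n)$ that vanish a.e.\ outside~$E$. This is the meaning of~\eqref{eq:torsion}. If~$E$ is compact, its integral is~$T_s(E)$. For~$E=B_R$ it equals~$\gamma_{n,s}(R^2-|x|^2)^s_+$, see~\cite{Get61}. We recall some standard properties.

\begin{lem}\label{lem:torsion}
The torsion function~$u$ of~$E$ is the largest nonnegative function~$v\in L^1(\R^n)$ that vanishes a.e.\ outside~$E$ and satisfies~$(-\Delta)^sv\le1$ in~$\R^n$. It is bounded. In the interior of~$E$ it is smooth and positive, and~$(-\Delta)^su=1$ there.
\end{lem}

\begin{proof}
Since~$J(v^+)\le J(v)$, we have~$u\ge0$. For~$0\le\varphi\in C_c^\infty(\R^n)$,
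\[
J(u)\le J((u-\eps\varphi)^+)\le J(u-\eps\varphi),
\]
and~$\eps\to0^+$ gives~$(-\Delta)^su\le1$. If~$v$ is as in the statement, its mollifications satisfy~$\E_s(v_\eps)\le\int v$, so~$v\in H^s(\R^n)$. Testing the inequality for~$v$ and the equation for~$u$ with~$(v-u)^+$ gives~$v\le u$. Boundedness and positivity follow by comparison with balls, and smoothness by interior regularity.
\end{proof}

For~$s\in(-1,0)$ we use the following classical facts, see~\cite[Chapter~II]{Lan72}. A compact set~$K$ carries an \emph{equilibrium measure}~$\mu$ of mass~$T_s(K)$, such that~$(-\Delta)^s\mu\le1$ in~$\R^n$, with equality at every interior point of~$K$. For~$K=\overline{B_R}$ this measure is again~$\gamma_{n,s}(R^2-|x|^2)_+^s$. Finally, $T_s$ is continuous along decreasing sequences of compact sets.

We denote by~$\mu_s^K$ the torsion function (if~$s>0$) or the equilibrium measure (if~$s<0$) of~$K$, divided by~$\gamma_{n,s}$. It is $s$-admissible when it is nonzero, and
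\begin{equation}\label{eq:mass}
\mu_s^K(\R^n)=\omega_sR_s(K)^{n+2s}.
\end{equation}

\subsection{A Bochner identity}
Let~$\zeta$ be a smooth positive function in~$\R^{n+1}_+$ and let~$e:=e_{n+1}$. We set
\begin{gather*}
\phi:=\log\frac\zeta y,\qquad N:=y\nabla\phi,\qquad h:=N\cdot e,\qquad Z:=P-1=|N|^2-1,\\
\sigma:=\frac\zeta{1+\zeta},\qquad\lambda:=\sigma(1+h)-h .
\end{gather*}
Notice that~$y\nabla\log\zeta=N+e$ and~$|N+e|^2=Z+2(1+h)$. The Hessian of~$\phi$ for the hyperbolic metric~$y^{-2}|dX|^2$, in the orthonormal frame~$\{y\pa_i\}$, is
\[
M:=y^2D^2\phi+e\otimes N+N\otimes e-hI .
\]
We also let~$S:=M-\lambda(I-N\otimes N)$.

\begin{lem}\label{lem:bochner}
Let~$s\in(-1,1)$ and suppose that~$L_s(g_s(\zeta))=0$. Then, for all~$t\in(-1,1)$,
\begin{equation}\label{eq:order}
y^2L_t(g_t(\zeta))=(s-t)\,m_t(\zeta)\,(1-P).
\end{equation}
Moreover, there are a smooth vector field~$b$ and a smooth function~$c$ such that
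\begin{equation}\label{eq:bochner}
\tfrac12y^2\Delta Z+b\cdot\nabla Z+cZ=|S|^2\qquad\text{in }\R^{n+1}_+ .
\end{equation}
In particular, if~$Z\le0$ in~$\R^{n+1}_+$ and~$Z$ vanishes at one point, then~$Z\equiv0$ and~$S\equiv0$.
\end{lem}

\begin{proof}
Let~$\psi:=\log\zeta$. Then~$\nabla(g_t(\zeta))=-m_t\nabla\psi$ and~$\nabla\log m_t=-(t+\frac n2\sigma)\nabla\psi$. Also, $\tr M=y^2\Delta\psi+1+h-nh$. Therefore
\begin{align*}
-\frac{y^2L_t(g_t(\zeta))}{m_t}
&=y^2\Delta\psi+(1+2t)(1+h)-\Big(t+\frac n2\sigma\Big)\big(Z+2(1+h)\big)\\
&=\tr M-n\lambda-\Big(t+\frac n2\sigma\Big)Z .
\end{align*}
For~$t=s$ this gives
\begin{equation}\label{eq:trace}
\tr M=n\lambda+\Big(s+\frac n2\sigma\Big)Z ,
\end{equation}
and~\eqref{eq:order} follows.

In the rest of the proof, $\simeq$ denotes equality up to a linear combination of~$Z$ and its first derivatives, with smooth coefficients. Let~$\pa_N:=yN\cdot\nabla$. The definition of~$M$ gives
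\begin{equation}\label{eq:DN}
y\pa_jN_i=M_{ij}-e_iN_j+h\delta_{ij},
\end{equation}
where~$e_i$ denotes the $i$-th component of~$e$. Multiplying by~$N_i$ and summing, we find that~$MN=\frac y2\nabla Z\simeq0$. Hence
\begin{gather*}
\pa_Nh=MN\cdot e-|N|^2+h^2\simeq-(1-h^2),\\
\pa_N\sigma=\sigma(1-\sigma)\,N\cdot(N+e)\simeq\sigma(1-\sigma)(1+h).
\end{gather*}
Since~$1-\lambda=(1-\sigma)(1+h)$ and~$1+\lambda=\sigma(1+h)+1-h$, we obtain
\[
\pa_N\lambda=(1+h)\pa_N\sigma-(1-\sigma)\pa_Nh\simeq1-\lambda^2 .
\]
By~\eqref{eq:trace}, it follows that~$\pa_N\tr M\simeq n(1-\lambda^2)$, and also that
\[
|S|^2=|M|^2-2\lambda(\tr M-MN\cdot N)+\lambda^2(n+Z^2)\simeq|M|^2-n\lambda^2 .
\]
The hyperbolic metric has Ricci curvature~$-n$ and Laplacian~$y^2\Delta-(n-1)y\pa_y$. Thus Bochner's formula for~$\phi$ yields
\[
\tfrac12y^2\Delta Z\simeq|M|^2+\pa_N\tr M-n|N|^2\simeq|S|^2+n\lambda^2+n(1-\lambda^2)-n=|S|^2,
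\]
which is~\eqref{eq:bochner}. The last claim is the strong maximum principle, which needs no sign condition on~$c$ when the maximum is zero.
\end{proof}

\begin{lem}\label{lem:rigid}
Suppose that~$Z\equiv0$, $S\equiv0$ and~$\pa_y\zeta>0$. Then there are~$x_0\in\R^n$ and~$R>0$ such that
\begin{equation}\label{eq:ellipsoid}
\frac{|x-x_0|^2}{1+\zeta}+\frac{y^2}\zeta=R^2\qquad\text{in }\R^{n+1}_+ .
\end{equation}
\end{lem}

\begin{proof}
We have~$1+h>0$, so we can set~$\varrho:=y/(\sigma(1+h))$. Formula~\eqref{eq:DN} becomes
\[
y\pa_jN_i=\sigma(1+h)\delta_{ij}-\lambda N_iN_j-e_iN_j .
\]
Since~$1+\lambda h=(1+h)(1-h+\sigma h)$, the case~$i=n+1$ reads
\[
y\nabla\log(1+h)=\sigma e-(1-h+\sigma h)N .
\]
Together with~$y\nabla\log\sigma=(1-\sigma)(N+e)$, this gives~$y\nabla\log\varrho=\lambda N$. Consequently~$\pa_j(\varrho N_i)=\delta_{ij}$ for~$i\le n$ and all~$j$. So, for some~$x_0$,
\[
V:=(x-x_0,\,y/\sigma)=\varrho(N+e)=\varrho y\nabla\log\zeta .
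\]
In particular~$\sigma|V|^2=2\sigma\varrho^2(1+h)=2\varrho y$. The gradient of the left-hand side of~\eqref{eq:ellipsoid} is
\[
\frac{2V-\sigma|V|^2\nabla\log\zeta}{1+\zeta}=0. \qedhere
\]
\end{proof}

\subsection{The gradient estimate: proof of Theorem~\ref{thm:P}}
We write~$\Phi:=\Phi_s[\mu]$, $m:=m_s(\zeta)$ and~$A:=-y\pa_y\Phi>0$. Since~$y\nabla\Phi=-m(N+e)$,
\begin{equation}\label{eq:Z}
m^2Z=y^2|\nabla\Phi|^2-2mA=y^2|\nabla_x\Phi|^2-A(2m-A).
\end{equation}
We first deal with the region where~$\Phi$ is small.

\begin{lem}\label{lem:small}
Let~$s\in(-1,1)$. Let~$\mu$ be a positive continuous function, with~$\Phi_s[\mu]$ finite, such that
\begin{equation}\label{eq:A1}
\frac1{|B|}\int_B\mu\le C_0\inf_B\mu\qquad\text{for every ball }B\subset\R^n .
\end{equation}
Then there is~$\eta=\eta(n,s,C_0)>0$ such that~$Z<0$ wherever~$\Phi<\eta$.
\end{lem}

\begin{proof}
Fix~$X$, and let~$p:=n+2s$ and~$I_j:=\int|X-z|^{-p-j}\dd\mu(z)$. Then~$\Phi=\kappa_sI_0$, $|\nabla\Phi|\le p\kappa_sI_1$ and~$A=p\kappa_sy^2I_2$. By~\eqref{eq:Z},
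\[
m^2Z\le p\Phi A\left(\frac{I_1^2}{I_0I_2}-\frac{2m}{p\Phi}\right).
\]
By~\eqref{eq:infty}, $2m/(p\Phi)\to1$ as~$\Phi\to0$. It therefore suffices to bound~$I_1^2/(I_0I_2)$ away from~$1$.

Let~$\iota:=y^{n-p-2}\inf_{B_{3y}(x)}\mu$. We apply~\eqref{eq:A1} to the balls~$B_{3\cdot2^jy}(x)$, $j\ge0$. Since~$p+2>n$, summing over dyadic annuli gives~$I_2\le CC_0\iota$. On the other hand, $|X-z|^{-1}$ is at least~$1/(\sqrt2y)$ in~$B_y(x)$ and at most~$1/(\sqrt5y)$ in~$B_{3y}(x)\setminus B_{2y}(x)$. Hence
\[
I_2-\frac{I_1^2}{I_0}=\min_{a\in\R}\int\big(|X-z|^{-1}-a\big)^2|X-z|^{-p}\dd\mu(z)\ge\frac\iota C,
\]
where~$C$ depends only on~$n$ and~$s$. Thus~$I_1^2/(I_0I_2)\le1-1/(C^2C_0)$.
\end{proof}

The function~$\jx^{-\beta}$ satisfies~\eqref{eq:A1} when~$0\le\beta<n$. Indeed, it is comparable to a constant on~$B_r(x)$ if~$r\le\jx/2$, and otherwise~$B_r(x)\subset B_{3r}(0)$.

\begin{proof}[Proof of Theorem~\ref{thm:P}]
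Mollification preserves admissibility, and~$\Phi$ and~$\nabla\Phi$ converge pointwise under it. To prove~\eqref{eq:P}, we may therefore assume that~$\mu=u\in C_c^\infty(\R^n)$.

We use a continuity argument. Let~$\beta:=0$ if~$s>0$, and fix~$\beta\in(-2s,n)$ if~$s<0$. Given~$\theta_0\in(0,1)$ and a small~$\eps>0$, consider
\[
\mu_\theta:=\theta u+\eps\jx^{-\beta},\qquad\theta\in[0,\theta_0],
\]
and the corresponding functions~$\Phi_\theta$ and~$Z_\theta$. The functions~$\mu_\theta$ are comparable to~$\jx^{-\beta}$, so Lemma~\ref{lem:small} holds with some~$\eta$ independent of~$\theta$. We claim that
\begin{equation}\label{eq:claim}
\begin{gathered}
Z_0<0\text{ in }\R^{n+1}_+,\text{ and there is a compact set }Q\subset\R^{n+1}_+\\
\text{such that }Z_\theta<0\text{ outside }Q\text{ for all }\theta\in[0,\theta_0].
\end{gathered}
\end{equation}
The constants below may depend on~$u$, $\eps$ and~$\theta_0$, but not on~$\theta$.

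\smallskip
\emph{The case~$s>0$.} Let~$U:=\kk^s_y*\mu_\theta=sy^{2s}\Phi_\theta$. Then
\begin{equation}\label{eq:2mA}
2m-A=2\big(m_s(\zeta)-sg_s(\zeta)\big)+\frac1s\,y^{1-2s}\pa_yU .
\end{equation}
For~$\theta=0$, $U$ is constant. So~$Z_0$ depends only on~$y$, and it is negative by~\eqref{eq:g1} and~\eqref{eq:Z}.

As~$y\to0$ we have~$\zeta\to0$ uniformly, because~$U\ge\eps$. By~\eqref{eq:CS} and~\eqref{eq:g1}, the right-hand side of~\eqref{eq:2mA} converges uniformly to
\[
2\ell_s\big(1-\theta\gamma_{n,s}(-\Delta)^su\big)\ge2\ell_s(1-\theta_0).
\]
Also, $A\ge2\eps y^{-2s}$ and~$|\nabla_x\Phi_\theta|\le Cy^{-2s}$ by~\eqref{eq:kernels}. Hence, for all~$x$ and for~$y$ below some~$y_0>0$,
\[
m^2Z_\theta\le Cy^{2-4s}-2\eps\ell_s(1-\theta_0)y^{-2s}<0 .
\]
For~$y$ above some~$y_1$ we have~$\Phi_\theta\le Cy^{-2s}<\eta$, so~$Z_\theta<0$. Finally, $Z_\theta-Z_0\to0$ as~$|x|\to\infty$, uniformly in~$\theta$ and~$y\in[y_0,y_1]$. This proves~\eqref{eq:claim}.

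\smallskip
\emph{The case~$s<0$.} By the choice of~$\beta$, the function~$\Phi_s[\jx^{-\beta}]$ is bounded, and it is~$O(|X|^{-2s-\beta})$ at infinity. For small~$\eps$, \eqref{eq:riesz} gives~$\Phi_\theta\le\frac{1+\theta_0}2g_s(0)$, so~$Z_\theta$ is well defined. The constant in~\eqref{eq:A1} for~$\mu_0$ does not depend on~$\eps$. Hence Lemma~\ref{lem:small} gives~$Z_0<0$ everywhere if~$\eps$ is small.

It remains to consider the sets~$\{\Phi_\theta\ge\eta\}$, which are uniformly bounded. On them, $\zeta$ stays in a compact subset of~$(0,\infty)$, so~$m\ge1/C$. There we also have~$y^{-2s}/C\le A\le Cy^{-2s}$ by~\eqref{eq:kernels}, and~$|\nabla_x\Phi_\theta|\le C$ because~$|\nabla\mu_\theta|\le C\jx^{-\beta}$. Since~$0<-2s<2$, \eqref{eq:Z} shows that~$Z_\theta<0$ for small~$y$. This proves~\eqref{eq:claim}.

\smallskip
Suppose now that~$\max_QZ_\theta\ge0$ for some~$\theta\le\theta_0$, and take the least such~$\theta$. Then~$Z_\theta\le0$ in~$\R^{n+1}_+$, with equality somewhere. By Lemma~\ref{lem:bochner}, $Z_\theta\equiv0$, which contradicts~\eqref{eq:claim}. Thus~$Z_{\theta_0}<0$. Letting~$\eps\to0$ and then~$\theta_0\to1$, we obtain~\eqref{eq:P}.

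\smallskip
Finally, let~$\mu$ be any $s$-admissible measure with~$P=1$ at one point. By Lemmata~\ref{lem:bochner} and~\ref{lem:rigid}, \eqref{eq:ellipsoid} holds, say with~$x_0=0$. Differentiating it in~$y$ and using~\eqref{eq:kernels}, we get
\[
\kk_y^{1+s}*\mu=\frac12y^{2s}m_s(\zeta)\frac{y\pa_y\zeta}\zeta
=\Big(\frac{y^2}\zeta\Big)^s(1+\zeta)^{-n/2}\,\frac{y^2}{y^2+\sigma^2|x|^2}.
\]
Let~$y\to0$. If~$|x|<R$, then~$y^2/\zeta\to R^2-|x|^2$. If~$|x|>R$, then~$\zeta\to|x|^2/R^2-1$. So the right-hand side tends to~$(R^2-|x|^2)_+^s$, locally uniformly away from~$\pa B_R$, and~$\mu$ has this density outside~$\pa B_R$. Since~$\zeta\sim|X|^2/R^2$ at infinity, \eqref{eq:infty} shows that~$\mu$ has mass~$\omega_sR^{n+2s}$. Hence~$\mu(\pa B_R)=0$.
\end{proof}

\section{Comparison between different orders and proof of the main results}\label{sec:compare}

By~\eqref{eq:order} and Theorem~\ref{thm:P}, if~$\zeta$ is associated with an $s$-admissible measure, then
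\begin{equation}\label{eq:sub}
L_t(g_t(\zeta))\ge0\quad\text{in }\R^{n+1}_+\qquad\text{for all }t\in(-1,s),
\end{equation}
and equality at one point forces the measure to be~$(R^2-|x-x_0|^2)^s_+$. We now compare this subsolution with solutions of order~$t$.

\subsection{A sharp substitute for the chain rule}

\begin{lem}\label{lem:positive}
Let~$0<t<s<1$. Let~$w\ge0$ be a bounded function such that~$w^s$ is $s$-admissible, and let~$\zeta$ be associated with~$w^s$. Then
\begin{equation}\label{eq:upper}
g_t(\zeta)\le\Phi_t[w^t]\qquad\text{in }\R^{n+1}_+ .
\end{equation}
Moreover, if~$w$ is continuous at~$x$, then
\begin{equation}\label{eq:lower}
ty^{2t}g_t(\zeta(x,y))\ge w^t(x)-\ell_ty^{2t}\qquad\text{for all }y>0 .
\end{equation}
\end{lem}

\begin{proof}
To prove~\eqref{eq:upper} we may mollify~$w^s$, and so assume that~$w$ is continuous. Let~$\Psi:=\Phi_t[w^t]-g_t(\zeta)$. By~\eqref{eq:sub},
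\[
\Big(\Delta+\frac{1-2t}y\pa_y\Big)(y^{2t}\Psi)=y^{2t}L_t\Psi\le0 .
\]
By~\eqref{eq:kernels} and~\eqref{eq:g3},
\[
ty^{2t}\Psi\ge\kk^t_y*w^t-(\kk^s_y*w^s)^{t/s}.
\]
The right-hand side tends to~$0$ as~$y\to0$ and as~$|X|\to\infty$. So~$\Psi\ge0$ by the maximum principle.

For~\eqref{eq:lower} we may assume that~$w(x)>0$. As~$y\to0$ we have~$sy^{2s}g_s(\zeta)\to w^s(x)$. Hence~$\zeta\to0$, and~$y^2/\zeta\to w(x)$ by~\eqref{eq:g2}. Now~\eqref{eq:P} implies that~$y\pa_y\log\zeta\le2$, that is, $y^2/\zeta$ is nondecreasing in~$y$. Thus~$y^2/\zeta\ge w(x)$ for all~$y$, and~\eqref{eq:lower} follows from~\eqref{eq:g3}.
\end{proof}

\begin{prop}\label{prop:chain}
Let~$0<t<s\le1$ and~$a\ge0$. Let~$w$ be measurable, with~$0\le w\le C\jx^d$ for some~$d\in[0,2)$. Then, in the sense of distributions,
\[
\gamma_{n,s}(-\Delta)^sw^s\le a^s\ \text{ in }\R^n\qquad\Longrightarrow\qquad
\gamma_{n,t}(-\Delta)^tw^t\le a^t\ \text{ in }\R^n .
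\]
\end{prop}

\begin{proof}
Suppose first that~$u:=w^s\in C_c^\infty(\R^n)$, $u\not\equiv0$ and~$a>0$. By homogeneity we can take~$a=1$. If~$s<1$, Lemma~\ref{lem:positive} gives~$w^t-\kk^t_y*w^t\le\ell_ty^{2t}$. Hence, for~$0\le\varphi\in C_c^\infty(\R^n)$,
\[
\int_{\R^n}w^t\,\frac{\varphi-\kk^t_y*\varphi}{y^{2t}}\le\ell_t\int_{\R^n}\varphi ,
\]
and the claim follows from~\eqref{eq:CS}. If~$s=1$, then~$\gamma_{n,s'}(-\Delta)^{s'}u\le1+o(1)$ uniformly as~$s'\to1^-$. We apply the previous case to~$u^{1/s'}$ and pass to the limit.

In general, fix~$\beta\in(sd,2s)$. The second differences of~$\jx^\beta$ with step~$z$ are bounded by~$C\min\{|z|^2,|z|^\beta\}$, so~$(-\Delta)^s\jx^\beta$ is bounded. Let~$\rho_j$ be standard mollifiers. Let~$\chi_j$ be smooth convex functions that vanish on~$(-\infty,0]$, satisfy~$0\le\chi_j'\le1$, and converge uniformly to the positive part. Set
\[
v_j:=\chi_j\big(\rho_j*w^s-j^{-1}\jx^\beta\big)\in C_c^\infty(\R^n).
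\]
By convexity, $(-\Delta)^s\chi_j(v)\le\chi_j'(v)(-\Delta)^sv$, so~$\gamma_{n,s}(-\Delta)^sv_j\le a^s+C/j$. Therefore
\[
\gamma_{n,t}(-\Delta)^tv_j^{t/s}\le(a^s+C/j)^{t/s}.
\]
We have~$v_j^{t/s}\to w^t$ a.e.\ and~$v_j^{t/s}\le C\jx^{td}$, while~$|(-\Delta)^t\varphi|\le C\jx^{-n-2t}$ for every test function~$\varphi$. We conclude by dominated convergence.
\end{proof}

Proposition~\ref{prop:chain} and Lemma~\ref{lem:torsion} show that the normalized torsion functions of any bounded Borel set satisfy
\begin{equation}\label{eq:mono}
\gamma_{n,t}(-\Delta)^tw_s^t\le1\quad\text{and}\quad w_s\le w_t\quad\text{in }\R^n,\qquad\text{for }0<t<s\le1 .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:main}}
We need the analogue of~\eqref{eq:upper} for negative orders.

\begin{lem}\label{lem:negative}
Let~$-1<t<s<0$. Let~$\mu$ be $s$-admissible and supported in a compact set~$K$, and let~$\zeta$ be associated with~$\mu$. Then there is a nonnegative measure~$\nu$ on~$K$, of mass~$\omega_tR_t(K)^{n+2t}$, such that~$g_t(\zeta)\le\Phi_t[\nu]$ in~$\R^{n+1}_+$.
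\end{lem}

\begin{proof}
Let~$K_\delta$ be the closed $\delta$-neighborhood of~$K$, let~$\nu_\delta:=\mu_t^{K_\delta}$, and set~$\Psi:=\Phi_t[\nu_\delta]-g_t(\zeta)$. It suffices to show that~$\Psi\ge0$. We can then take as~$\nu$ a weak limit of~$\nu_\delta$ along a sequence~$\delta\to0$.

We have~$L_t\Psi\le0$, and~$\Psi\to0$ at infinity. The points of~$K$ are interior to~$K_\delta$, so~$\Phi_t[\nu_\delta]=g_t(0)$ on~$K$ by~\eqref{eq:riesz}. Since~$g_t(\zeta)\le g_t(0)$, Fatou's lemma gives~$\liminf\Psi\ge0$ at these points. Outside~$K$, the function~$g_t(\zeta)$ is continuous up to~$\{y=0\}$. Thus~$\Psi$ is lower semicontinuous in the closed half-space if we set~$\Psi:=0$ on~$K$.

Suppose that~$\inf\Psi<0$. For~$r$ large and~$\eps$ small, the minimum of~$\Psi-\eps y^{-2t}$ over~$\{|X|\le r,\ y\ge0\}$ is attained neither on~$\{|X|=r\}$ nor on~$K$. By the strong maximum principle, it is attained at a point~$(x,0)$ with~$|x|<r$ and~$x\notin K$.

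Near this point, $\Phi_s[\mu]$ is smooth and even in~$y$. The derivative of~$g_t\circ g_s^{-1}$ is~$\zeta^{s-t}$, which is bounded there. Moreover, $\Phi_t[\nu_\delta]$ decreases in~$y$. Hence~$\Psi(x,y)\le\Psi(x,0)+Cy^2$. As~$-2t<2$, we get~$\Psi(x,y)-\eps y^{-2t}<\Psi(x,0)$ for small~$y>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: orders of the same sign.} Let~$t<s$ both lie in~$(-1,0)$ or both in~$(0,1)$. We may assume that~$R:=R_s(K)>0$. Let~$\zeta$ be associated with~$\mu_s^K$. There is a measure~$\nu$ on~$K$ such that
\begin{equation}\label{eq:Psi}
\Psi:=\Phi_t[\nu]-g_t(\zeta)\ge0\qquad\text{and}\qquad\nu(\R^n)\le\omega_tR_t(K)^{n+2t}.
\end{equation}
For negative orders this is Lemma~\ref{lem:negative}. For positive orders we take~$\nu:=w_s^t$, and use~\eqref{eq:upper}, \eqref{eq:mono} and~\eqref{eq:mass}. Since~$\zeta\sim|X|^2/R^2$, \eqref{eq:infty} gives
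\begin{equation}\label{eq:limit}
0\le\frac{n+2t}2\lim_{|X|\to\infty}|X|^{n+2t}\Psi(X)=\frac{\nu(\R^n)}{\omega_t}-R^{n+2t}\le R_t(K)^{n+2t}-R^{n+2t}.
\end{equation}

\emph{Step 2: the orders~$-1$, $0$ and~$1$.} For~$0<t<s<1$, \eqref{eq:limit} says that~$\int_Kw_s^t\ge\omega_tR_s(K)^{n+2t}$. Letting~$t\to0$ we obtain~$R_0(K)\ge R_s(K)$.

Let~$s_0\in\{0,1\}$. If~$\E_{s_0}(\mu)$ is finite, then~$\E_s(\mu)\to\E_{s_0}(\mu)$ as~$s\to s_0^-$. Also, $T_s(\overline{B_1})=\gamma_{n,s}\omega_s$ is continuous in~$s$. Hence~$R_{s_0}(K)\le\lim_{s\to s_0^-}R_s(K)$.

Next, let~$s\in(-1,0)$ and~$p:=n+2s$. By Jensen's inequality,
\[
\Cp_p(K)\le\Cp_{n-2}(K)=R_{-1}(K).
\]
The equilibrium measure of the ball gives
\[
\Cp_p(\overline{B_1})^{-p}=\frac{g_s(0)}{\kappa_s\omega_s}=\frac{\Gamma(-s)\Gamma(\frac n2+s+1)}{\Gamma(\frac n2)} .
\]
This tends to~$1$ as~$s\to-1$, and it equals~$1+O(p^2)$ if~$n=2$. So~$\Cp_p(\overline{B_1})\to1$ in every dimension, and~\eqref{eq:cap} gives~$\lim_{s\to-1^+}R_s(K)\le R_{-1}(K)$. With Step~1, this proves the monotonicity on~$[-1,1]$.

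\emph{Step 3: equality.} Let~$R_t(K)=R_s(K)=R>0$. By monotonicity, we can shrink~$[t,s]$ and assume that we are in the setting of Step~1. For large~$r$, let
\[
F(r):=\int_{\Sph^n_+}\Psi(r\vartheta)\,\vartheta_{n+1}^{1+2t}\dd\vartheta\ge0 .
\]
Far from the origin~$\Psi$ is smooth and even in~$y$, so~$y^{1+2t}\pa_y\Psi\to0$ as~$y\to0$. Integrating~$\operatorname{div}(y^{1+2t}\nabla\Psi)\le0$ over half-annuli, we see that~$r^{n+1+2t}F'(r)$ is nonincreasing. Equivalently, $F$ is a concave function of~$r^{-n-2t}$. By~\eqref{eq:limit}, $F=o(r^{-n-2t})$ as~$r\to\infty$, and so~$F\equiv0$.

Thus~$\Psi$ vanishes near infinity, and equality holds there in~\eqref{eq:sub}. By Theorem~\ref{thm:P} and~\eqref{eq:mass}, $\mu_s^K=(R^2-|x-x_0|^2)_+^s$. In particular~$\overline{B_R(x_0)}\subset K$.

Outside this ball, $(-\Delta)^s\mu_s^K$ is real analytic and tends to~$0$ at infinity. So it cannot equal~$1/\gamma_{n,s}$ on an open subset of the exterior. Hence~$K$ has no interior points outside~$\overline{B_R(x_0)}$, which proves the last claim.
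\end{proof}

\begin{rem}
Step~3, applied to~$K=\overline{B_R(x_0)}$, shows that~$P\equiv1$ for~$\mu=(R^2-|x-x_0|^2)_+^s$. So equality in~\eqref{eq:P} does occur for balls.
\end{rem}

\subsection{Proof of Theorem~\ref{thm:pointwise} and Corollary~\ref{cor:serrin}}

\begin{proof}[Proof of Theorem~\ref{thm:pointwise}]
For~$t>0$ the inequality is contained in~\eqref{eq:mono}. To treat~$w_0$, let~$\overline{B_r(x)}\subset\Om$. The first inequality in~\eqref{eq:mono} holds pointwise at~$x$. As~$t\to0$, we have~$w_s^t-1=O(t)$ in~$C^2(\overline{B_r(x)})$, so~$B_r(x)$ contributes~$O(t)$ to the singular integral. By~\eqref{eq:cns},
\[
\frac{|\Sph^{n-1}|}{2t}\left[\Big(\frac{w_s(x)}{r^2}\Big)^t-1\right]\le\int_{\Om\setminus B_r(x)}\frac{w_s^t(z)}{|x-z|^{n+2t}}\dd z+O(t).
\]
In the limit we obtain~$w_s(x)\le w_0(x)$.

Suppose now that~$w_s(\bar x)=w_t(\bar x)$ for some~$\bar x\in\Om$. By monotonicity we may assume that~$0<t<s<1$. By~\eqref{eq:mono}, the function~$D:=w_t^t-w_s^t$ satisfies
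\begin{equation}\label{eq:D}
D\ge0\quad\text{in }\R^n\qquad\text{and}\qquad(-\Delta)^tD\ge0\quad\text{in }\Om .
\end{equation}
Since~$D(\bar x)=0$, it follows that~$D=0$ a.e., and so~$\gamma_{n,t}(-\Delta)^tw_s^t(\bar x)=1$. Let~$\zeta$ be associated with~$w_s^s$, and let~$\Psi:=\Phi_t[w_s^t]-g_t(\zeta)$. By Lemma~\ref{lem:positive} and~\eqref{eq:CS},
\begin{equation}\label{eq:vanish}
0\le t\Psi(\bar x,y)\le\ell_t-\frac{w_s^t(\bar x)-\kk_y^t*w_s^t(\bar x)}{y^{2t}}\longrightarrow0\qquad\text{as }y\to0 .
\end{equation}

We claim that~$\Psi\equiv0$. Otherwise~$\Psi>0$, since~$\Psi\ge0$ and~$L_t\Psi\le0$. The function
\[
H:=1-|x-\bar x|^2+\frac{n}{2+2t}\,y^2
\]
satisfies~$L_tH=0$, and~$\Psi\ge\delta H$ on~$\{y=1\}$ for some~$\delta>0$. The maximum principle in the bounded set~$\{H>0,\ 0<y<1\}$ gives~$\Psi+\eps y^{-2t}\ge\delta H$ there, for every~$\eps>0$. Hence~$\Psi(\bar x,y)\ge\delta$ for~$y<1$, contradicting~\eqref{eq:vanish}.

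So equality holds in~\eqref{eq:sub}, and~$w_s=(R^2-|x-x_0|^2)_+$ a.e. Since~$w_s$ is positive in~$\Om$ and vanishes a.e.\ outside, $\Om$ equals~$B_R(x_0)$ up to a null set.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:serrin}]
Let~$x\in\pa\Om$ and let~$\nu(x)$ be the exterior normal. Then~$2q_s(x)$ is the limit of~$w_s(x-\tau\nu(x))/\tau$ as~$\tau\to0^+$. The continuous function~$D=w_t^t-w_s^t$ satisfies~\eqref{eq:D}, and it is positive in~$\Om$ by Theorem~\ref{thm:pointwise}. For such a function, the fractional Hopf lemma~\cite{GS16} states that~$\liminf_{\tau\to0^+}\tau^{-t}D(x-\tau\nu(x))>0$. This means that~$q_t(x)>q_s(x)$.

Finally, $q_1=n|\pa_\nu u_1|$ has integral~$n|\Om|$ over~$\pa\Om$, by the divergence theorem. This gives~\eqref{eq:HK}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:FH}}

\begin{proof}
We may assume that~$\alpha:=\alpha_s(\Sigma)<2s$. We first recall how~\eqref{eq:alpha} produces a homogeneous subsolution in~$\R^n$.

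Let~$f\ge0$ be a minimizer, let~$\Lambda$ be the minimum, and set
\[
\mathcal Q(v):=\int_{\Sph^n_+}y^{1-2s}\big(|\nabla_{\Sph^n}v|^2-\Lambda v^2\big).
\]
For smooth~$\varphi\ge0$, we have~$\mathcal Q((f-\eps\varphi)^+)\ge0$ and~$(f-\eps\varphi)^-\le\eps\varphi$. So~$\mathcal Q(f-\eps\varphi)\ge-C\eps^2$, and the associated bilinear form satisfies~$\mathcal Q(f,\varphi)\le0$.

Hence~$U(X):=|X|^\alpha f(X/|X|)$, extended evenly in~$y$, satisfies~$\operatorname{div}(|y|^{1-2s}\nabla U)\ge0$ weakly in~$\R^{n+1}$, with equality in~$\{y\ne0\}$. By~\cite{FKS82}, $U$ is locally bounded. Its trace~$u$ is $\alpha$-homogeneous and vanishes a.e.\ outside the cone over~$\Sigma$.

Let~$U_\eps$ and~$u_\eps$ be the mollifications in~$x$. The difference~$U_\eps-\kk^s_y*u_\eps$ solves the equation in~$\R^{n+1}_+$, vanishes continuously on~$\{y=0\}$, and is~$O(|X|^\alpha)$ at infinity. For~$\alpha<\beta<2s$, the solution~$\kk^s_y*\jx^\beta$ is bounded below by a positive multiple of~$|X|^\beta$. Comparing with small multiples of it, we get~$U_\eps=\kk^s_y*u_\eps$. In particular~$u\not\equiv0$. The subsolution property and~\eqref{eq:CS} give~$(-\Delta)^su_\eps\le0$, and so~$(-\Delta)^su\le0$ in~$\R^n$.

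Now let~$w:=u^{1/s}$, which is homogeneous of degree~$d:=\alpha/s<2$. Let~$0\le\varphi\in C^\infty_c(B_{1/2})$ have integral one. Proposition~\ref{prop:chain}, with~$a=0$, gives
\[
\int_{B_1}w^t(-\Delta)^t\varphi\le-\int_{\R^n\setminus B_1}w^t(-\Delta)^t\varphi\qquad\text{for all }t\in(0,s).
\]
We let~$t\to0$. Since~$(-\Delta)^t\varphi\to\varphi$ uniformly, the left-hand side tends to~$\int_{\{w>0\}}\varphi$. For~$|x|\ge1$,
\[
-(-\Delta)^t\varphi(x)=c_{n,t}|x|^{-n-2t}\big(1+O(|x|^{-1})\big).
\]
So, by homogeneity, the right-hand side equals
\[
\frac{c_{n,t}}{(2-d)t}\int_\Sigma w^t\dd\mathcal H^{n-1}+O(t).
\]
By~\eqref{eq:cns}, $c_{n,t}/t\to2/|\Sph^{n-1}|$. Therefore
\[
\int_{\{w>0\}}\varphi\le\frac2{2-d}\,\frac{|\Sigma|}{|\Sph^{n-1}|}.
\]
Concentrating~$\varphi$ at a density point of~$\{w>0\}$, we can make the left-hand side arbitrarily close to~$1$. Hence~$d\ge2(1-|\Sigma|/|\Sph^{n-1}|)$, which is the first claim. The second follows by adding the bounds for~$\Sigma_1$ and~$\Sigma_2$.
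\end{proof}

\end{document}
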